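\documentclass[12pt,leqno]{amsart}
\usepackage{amsthm,amstext,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BR}{\mathcal{B}}
\newcommand{\BC}{\mathcal{B}^{\mathbb{C}}}

\begin{document}

\title[Embedding capacity of Bernstein spaces]{The embedding capacity of Bernstein spaces\\and universal flows of finite mean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge1$ and every compact set $S\subset\R^k$ we find the optimal constant in the problem of embedding $\R^k$-flows in the translation on bounded complex functions band-limited in $S$. The constant is the Lebesgue measure of the interior of $S$. Every free minimal flow, and more generally every flow with the marker property, embeds if its mean dimension is smaller, while every larger value is the mean dimension of a free minimal flow which does not embed. Thus the constant is half the mean dimension of the target exactly when the boundary of $S$ is a null set. For such spectra we show that, away from one critical value, the measure of $S$ alone decides whether a given flow with the marker property embeds. Finally, for every $\alpha>0$ we describe a flow of mean dimension $\alpha$ which contains all flows with the marker property of mean dimension less than $\alpha$.
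\end{abstract}

\maketitle

\section{Main results}

The subject of this paper is the representation of abstract flows by band-limited functions. Fix an integer $k\ge1$. A \textbf{flow} $(X,\R^k,T)$, usually written $X$, is a continuous action $(t,x)\mapsto T_tx$ of $\R^k$ on a nonempty compact metric space. It is \textbf{free} if $T_tx\ne x$ whenever $t\ne0$, and \textbf{minimal} if all orbits are dense. An \textbf{embedding} of one flow in another is a continuous equivariant injection.

The \textbf{spectrum} of a bounded continuous function $v:\R^k\to\CC$ is the support of its distributional Fourier transform $\hat v$, taken with the kernel $e^{-2\pi\sqrt{-1}t\cdot\xi}$. For a compact set $S\subset\R^k$ let $\BC(S)$ consist of all such $v$ with spectrum in $S$ and $\|v\|_\infty\le1$. This is the unit ball of the \textbf{Bernstein space} of $S$. For $S=-S$ let $\BR(S)$ be the set of its real-valued members. Both sets are compact for the distance
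$$D(v,w)=\sum_{n=1}^\infty2^{-n}\|v-w\|_{L^\infty([-n,n]^k)},$$
and the translation $\sigma_tv=v(\cdot+t)$ makes them flows. We write $|S|$ for the Lebesgue measure of $S$ and $S^\circ$ for its interior.

For $k=1$, suitable countable products of these flows contain every flow \cite{GJ1,JQT}. A single one cannot, because its \textit{mean dimension} \cite{G,LW} is finite: Jin, Qiao and Tu \cite{JQT} proved that $\mdim\BC([a,b])=2(b-a)$. Gutman and Jin \cite[Conjecture 4.3]{GJ2} conjectured that a real flow embeds in $\BR([-a,a])$ once its mean dimension, and the dimensions of its sets of periodic points, are less than half of those of the target. They proved the following case.

\begin{theorem}[{\cite[Theorem 5.1]{GJ2}}]\label{gj}
Let $k=1$. If $X$ is an extension of the solenoid $\varprojlim\R/n!\Z$ and $\mdim X<b-a$, then $X$ embeds in $\BC([a,b])$.
\end{theorem}

Shi \cite{S1} gave another proof and treated suspensions under a constant roof function. In these results every orbit comes with a lattice on which one can sample and interpolate. A general minimal flow, for example a weakly mixing one, has no such structure.

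Much more is known for discrete groups. Following Lindenstrauss \cite{L}, sharp embedding theorems were proved by Gutman and Tsukamoto \cite{GT2} for $\Z$ and by Gutman, Qiao and Tsukamoto \cite{GQT} for $\Z^k$; see \cite{S2,GL} for recent extensions. The papers \cite{GT2,GQT} use Bernstein spaces of intervals and boxes as targets, but their embeddings commute only with integer translations. So we ask:
\begin{itemize}\item
Given a compact set $S\subset\R^k$, what is the largest number $c$ such that all free minimal flows of mean dimension less than $c$ embed in $\BC(S)$?
\end{itemize}

We answer this for all $k$ and all $S$. As in the discrete case, minimality enters only through markers. An \textbf{$(r,R)$-marker} is a continuous function $h:X\to[0,\infty)$ which vanishes identically on no orbit and satisfies
$$h(x)h(T_tx)=0\qquad(x\in X,\ r\le|t|\le R).$$
A flow has the \textbf{marker property} if it has a $(1,R)$-marker for every $R>1$. Such a flow is free. A free minimal flow has the marker property, since $h$ may be any nonzero nonnegative continuous function supported close enough to a point. The property passes to extensions.

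\begin{theorem}[Main theorem 1]\label{main1}
Let $k\ge1$.
\begin{enumerate}
\item If $X$ has the marker property, $S\subset\R^k$ is compact and $\mdim X<|S^\circ|$, then $X$ embeds in $\BC(S)$.
\item For every $\alpha>0$ there is a free minimal flow of mean dimension $\alpha$ which embeds in no $\BC(S)$ with $|S^\circ|<\alpha$.
\end{enumerate}
For $S=-S$ both assertions hold with $\BR(S)$ and $|S^\circ|/2$ in place of $\BC(S)$ and $|S^\circ|$.
\end{theorem}

For $k=1$ and $S$ an interval, assertion (1) confirms the conjecture of Gutman and Jin for flows with the marker property. Freeness alone would not be enough (Remark \ref{free}). For general $S$ the answer differs from what the discrete theory suggests, because the mean dimension of the target sees all of $S$.

\begin{proposition}\label{mdim}
For every compact $S\subset\R^k$ we have $\mdim\BC(S)=2|S|$.
\end{proposition}

Hence the optimal constant is half the mean dimension of the target if and only if $|\partial S|=0$. If $S$ is a Cantor set of large measure, then $\BC(S)$ has large mean dimension and yet omits free minimal flows of every positive mean dimension.

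\medskip

Theorem \ref{main1} is about the worst flow of a given mean dimension. For one particular flow the position and shape of the spectrum might matter. Indeed, by \cite{JQT} the conjugacy class of $\BC(I)$ determines an interval $I$ up to sign. This leads to a second question:
\begin{itemize}\item
Which Bernstein spaces contain a given flow?
\end{itemize}

\begin{theorem}\label{change}
Suppose that $X$ has the marker property and embeds in $\BC(S)$. Then $X$ embeds in $\BC(S_1)$ for every compact $S_1$ with $|S_1^\circ|>|S|$.
\end{theorem}

Let $\beta(X)$ be the infimum of $|S|$ over all $S$ such that $X$ embeds in $\BC(S)$. For spectra with null boundary, a flow with the marker property therefore embeds if $|S|>\beta(X)$ and does not embed if $|S|<\beta(X)$. By the preceding results, $\frac12\mdim X\le\beta(X)\le\mdim X$.

\medskip

Lastly we return to universal flows. To hold all free minimal flows of mean dimension less than $\alpha$, a Bernstein space needs mean dimension at least $2\alpha$. In dimension theory the corresponding loss disappears when cubes are replaced by Menger's universal compacta.
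\begin{itemize}\item
Is there a flow of mean dimension $\alpha$ which contains all free minimal flows of mean dimension less than $\alpha$?
\end{itemize}

Let $S$ be a closed cube of volume $\alpha/2$. Let $(v_j,r_j)_{j\ge1}$ list, infinitely often each, all pairs formed by a point of a fixed countable dense subset of $\BC(S)$ and a positive rational number. Put $\chi_j(v)=\max\{r_j-D(v,v_j),0\}$. We define $\mathcal M_\alpha$ to be the set of sequences $(v,g_1,g_2,\dots)$, where $v\in\BC(S)$ and the $g_j:\R^k\to\R$ are continuous functions with
$$|g_j(t)|=\chi_j(\sigma_tv)\qquad(j\ge1,\ t\in\R^k).$$
It carries the topology of locally uniform convergence in each coordinate, and $\R^k$ acts by translation.

\begin{theorem}[Main theorem 2]\label{main2}
For every $\alpha>0$, $\mathcal M_\alpha$ is a flow of mean dimension $\alpha$. Every flow with the marker property and mean dimension less than $\alpha$ embeds in $\mathcal M_\alpha$.
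\end{theorem}

Section 2 collects the tools. In Section 3 we construct towers which can be read from a signal of arbitrarily narrow spectrum. Section 4 proves Theorem \ref{main1}(1) and Theorem \ref{change}. Section 5 proves Theorem \ref{main1}(2); the boundary of the spectrum is handled there by testing an embedding against a Gaussian random field. Section 6 proves Theorem \ref{main2}, and Section 7 discusses the hypotheses and what remains open. The lower bound in Proposition \ref{mdim}, which none of the theorems needs, is in the appendix.

\section{Preliminaries for mean dimension and Bernstein spaces}

\subsection{Mean dimension}
Let $(X,d)$ be a compact metric space. A continuous map on $X$ is an \textbf{$\epsilon$-embedding} if its fibers have diameter less than $\epsilon$. The number $\Widim_\epsilon(X,d)$ is the least dimension of a compact metrizable space receiving an $\epsilon$-embedding of $X$. Equivalently, it is the least $n$ such that $X$ has a finite open cover of multiplicity at most $n+1$ by sets of diameter less than $\epsilon$. For a flow we put $Q_L=[0,L]^k$, $d_L(x,y)=\max_{t\in Q_L}d(T_tx,T_ty)$ and
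$$\mdim X=\lim_{\epsilon\to0}\lim_{L\to\infty}L^{-k}\Widim_\epsilon(X,d_L).$$
This does not depend on $d$ and is monotone under embeddings \cite{G,LW}. For $\lambda>0$, the time change $T_t\mapsto T_{\lambda t}$ multiplies it by $\lambda^k$ and turns $\BC(S)$ into a flow conjugate to $\BC(\lambda S)$.

A continuous map is \textbf{light} if its fibers are totally disconnected. We treat injective and light maps together, using a parameter $\kappa\in\{1,2\}$. Let $\mathcal C_1$ be the family of nonempty compact subsets of $X$ and $\mathcal C_2$ the family of connected ones among them. We call a continuous map \textbf{$(\kappa,\epsilon)$-separating} if every member of $\mathcal C_\kappa$ on which it is constant has diameter less than $\epsilon$. A map which has this property for all $\epsilon$ is injective if $\kappa=1$ and light if $\kappa=2$.

The next lemma is the usual general position argument; compare \cite[Lemma 2.1]{GT1}. We give $\CC^N$ the maximum norm.

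\begin{lemma}\label{position}
Let $A:X\to\CC^N$ be continuous, with $\|A(x)-A(y)\|<\gamma$ whenever $d(x,y)<\epsilon$. If $\Widim_\epsilon(X,d)<\kappa N$, then there is a $(\kappa,\epsilon)$-separating map $u:X\to\CC^N$ with $\|u-A\|_\infty\le2\gamma$.
\end{lemma}
\begin{proof}
Take a finite open cover $(U_i)$ of mesh less than $\epsilon$ and multiplicity at most $\kappa N$, a subordinate partition of unity $\lambda=(\lambda_i)$, and points $x_i\in U_i$. Choose $a_i$ within $\gamma$ of $A(x_i)$ so that any $2N+1$ or fewer of the $a_i$ are affinely independent over $\R$. Then $u=\sum\lambda_ia_i$ is within $2\gamma$ of $A$. On a fiber of $u$ the vector $\lambda$ takes one value if $\kappa=1$, and finitely many values if $\kappa=2$. So $\lambda$ is constant on any member of $\mathcal C_\kappa$ inside a fiber, and such a member lies in some $U_i$.
\end{proof}

\subsection{Band-limited functions on a flow}
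For a continuous $f:X\to\CC$ put $I_f(x)(t)=f(T_tx)$. The map $I_f$ is continuous and equivariant, and every continuous equivariant map to $\BC(S)$ has this form. For $A\subset\R^k$ let $C_A(X)$ be the set of $f$ such that the spectra of all $I_f(x)$ lie in one compact subset of $A$. For compact $A$ this is a Banach space in the supremum norm. We write $\langle v,\psi\rangle=\int v\overline\psi$.

\begin{lemma}\label{sum}
Let $K$ be compact, and let $\Omega_1,\Omega_2,\dots$ be open sets disjoint from $K$ and from each other. Let $F=f+\sum g_n$, where $f\in C_K(X)$, $g_n\in C_{\Omega_n}(X)$ and $\sum\|g_n\|_\infty<\infty$. Then $I_F(x)$ determines $I_f(x)$ and every $I_{g_n}(x)$.
\end{lemma}
\begin{proof}
Let $\hat\varphi\in C_c^\infty(\Omega_n)$ equal $1$ near a compact set containing the spectra of all $I_{g_n}(x)$. Then $I_F(x)*\varphi=I_{g_n}(x)$.
\end{proof}

\begin{lemma}[Sampling]\label{sampling}
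Let $S$ be compact, $\delta>|S|$ and $\epsilon>0$. For all large $L$ there is a map $\Gamma v=(\langle v,\phi_i\rangle)_i$, given by at most $\delta L^k$ Schwartz functions $\phi_i$, with the following property. If $v$ is bounded with spectrum in $S$ and $\Gamma v=0$, then $|v|\le\epsilon\|v\|_\infty$ on $Q_L$.
\end{lemma}
\begin{proof}
Cover $S$ by $J$ open cubes of a common side $a$, with $Ja^k<\delta$. Choose real smooth functions $\hat\psi_j$, compactly supported in these cubes, with $\sum_j\hat\psi_j^2=a^{-k}$ near $S$. Put $\psi_{j,n}=\psi_j(\cdot-n/a)$ for $n\in\Z^k$. If $v\in L^2$ has spectrum close to $S$, then expanding $\hat v\hat\psi_j$ in a Fourier series on the $j$th cube gives
$$v=\sum_{j,n}\langle v,\psi_{j,n}\rangle\psi_{j,n}.$$
This identity holds pointwise for bounded $v$ with spectrum in $S$. To see it, apply it to $v(t)\varphi(st)$, where $\hat\varphi\in C_c^\infty$ and $\varphi(0)=1$, and let $s\to0$ using dominated convergence. Now take as $\phi_i$ the $\psi_{j,n}$ with $n/a\in[-r,L+r]^k$, where $r$ is large and independent of $L$.
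\end{proof}

Given $\epsilon>0$, apply the lemma with $\epsilon/4$ on the cube $[-r,L+r]^k$, where $r$ is large and fixed. This gives an $\epsilon$-embedding of $(\BC(S),D_L)$ in a complex space of dimension at most $\delta(L+2r)^k$. Therefore
\begin{equation}\label{upper}
\mdim\BC(S)\le2|S|.
\end{equation}

A closed set $\Sigma\subset X$ is an \textbf{$l$-base} if $(x,t)\mapsto T_tx$ is injective on $\Sigma\times Q_l$. The image $T_{Q_l}\Sigma$ is its \textbf{tower}. The next lemma stores almost $|\Omega|l^k$ complex numbers at each visit to an $l$-base. The constant $C$ does not depend on $l$.

\begin{lemma}[Interpolation]\label{interpolation}
Let $\Omega$ be a bounded open set and $0<\delta<|\Omega|$. There are a compact set $K\subset\Omega$, a constant $C>0$ and a finite family $\Psi$ of Schwartz functions with the following property. For every large $l$ there are $N\ge\delta l^k$ functions $\phi_1,\dots,\phi_N$, each of the form $\psi(\cdot-s)$ with $\psi\in\Psi$ and $s\in Q_l$, such that, writing
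$$A_f(x)=\big(\langle I_f(x),\phi_i\rangle\big)_{i=1}^N,$$
every continuous map $u:\Sigma\to\CC^N$ on an $l$-base $\Sigma$ equals $A_f|_\Sigma$ for some $f\in C_K(X)$ with $\|f\|_\infty\le C\|u\|_\infty$.
\end{lemma}
\begin{proof}
Choose $J$ disjoint closed cubes in $\Omega$, with centers $\xi_j$ and a common side $a'$, and $0<a<a'$ with $Ja^k>\delta$. Take a real smooth $\theta$ supported in $[-a'/2,a'/2]^k$ with $\sum_{n\in\Z^k}\theta(\xi+an)^2=a^{-k}$. Let $\Psi$ consist of the $\psi_j$ with $\hat\psi_j=\theta(\cdot-\xi_j)$. By Plancherel's theorem the functions $\psi_{j,n}=\psi_j(\cdot-n/a)$ are orthonormal. Put $C_0=\sup_t\sum_{j,n}|\psi_{j,n}(t)|$ and choose $r$ with $\int_{|t|>r}|\psi_j|\le1/(4C_0)$ for all $j$. Let the $\phi_i$ be the $\psi_{j,n}$ with $n/a\in[r,l-r]^k$. Their number is at least $\delta l^k$ for large $l$.

Given $u$, define a continuous function on the tower by
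$$g(T_tx)=\sum_iu_i(x)\phi_i(t)\qquad(x\in\Sigma,\ t\in Q_l).$$
By Tietze's theorem it extends to $X$ with $\|g\|_\infty\le C_0\|u\|_\infty$. For $x\in\Sigma$ the function $I_g(x)-\sum u_i(x)\phi_i$ vanishes on $Q_l$ and is bounded by $2C_0\|u\|_\infty$. Hence $\|A_g|_\Sigma-u\|_\infty\le\frac12\|u\|_\infty$. Repeating this with the error and summing, we get a continuous $g'$ with $A_{g'}|_\Sigma=u$ and $\|g'\|_\infty\le2C_0\|u\|_\infty$.

Finally fix $\hat\varphi\in C_c^\infty(\Omega)$ equal to $1$ on the $J$ cubes, and let $K$ be its support. The function $f(x)=\int g'(T_{-s}x)\varphi(s)\,ds$ satisfies $I_f(x)=I_{g'}(x)*\varphi$. So $f\in C_K(X)$ and $A_f=A_{g'}$, and we may take $C=2C_0\|\varphi\|_1$.
\end{proof}

We also need Landau's eigenvalue count \cite{La}. Let $P_A$ be the orthogonal projection of $L^2(\R^k)$ onto the functions whose Fourier transform vanishes off $A$.

\begin{lemma}\label{landau}
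Let $A$ be bounded and measurable, and let $Q$ be a translate of $Q_L$. As $L\to\infty$, the operator $1_QP_A1_Q$ has $(|A|+o(1))L^k$ eigenvalues in $[1/2,1]$. The same holds on $\ell^2(\Z^k)$, with $A\subset(-1/2,1/2)^k$ and $Q=\{0,\dots,L-1\}^k$.
\end{lemma}
\begin{proof}
The eigenvalues $\lambda$ lie in $[0,1]$ and $\sum\lambda=|A|L^k$. Moreover
$$\sum\lambda^2=\int|\widehat{1_A}(t)|^2\,|Q\cap(Q+t)|\,dt=(|A|+o(1))L^k.$$
Now use $|1_{[1/2,1]}(\lambda)-\lambda|\le2(\lambda-\lambda^2)$. The discrete case is identical.
\end{proof}

\section{Towers determined by a narrow band}

Let $h$ be an $(r,R)$-marker with $R\ge10r$. Two points of the open set $O_x=\{t:h(T_tx)>0\}$ are at distance less than $r$ or greater than $R$. So $O_x$ splits into \textbf{clusters}, the cluster of $t_0$ being $O_x\cap B(t_0,r)$. The barycenter $b$ of a cluster for the measure $h(T_tx)\,dt$ is called a \textbf{site} of $x$. The measure $m_b>0$ of the cluster is the \textbf{mass} of the site. A cluster lies within distance $r$ of its site, so distinct sites are at least $R-2r$ apart. Replacing $x$ by $T_sx$ translates the sites by $-s$.

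\begin{lemma}\label{sites}
\begin{enumerate}
\item There are $M,m_*>0$ such that every $x$ has a site $b$ with $|b|\le M$ and $m_b\ge m_*$.
\item If $x_j\to x$, then every site of $x$ is a limit of sites of $x_j$, with convergence of the masses.
\item If $x_j\to x$, and sites $b_j$ of $x_j$ with masses bounded away from zero converge to $b$, then $b$ is a site of $x$ and the masses converge to $m_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By compactness, for some $n$ the continuous function $x\mapsto\int_{B(0,n)}h(T_tx)\,dt$ has a positive minimum. The number of clusters meeting $B(0,n)$ is bounded.

(2) Let $t_0\in O_x$. Then $t_0\in O_{x_j}$ for large $j$. The mass and barycenter of its cluster are given by integrals over the fixed ball $B(t_0,r)$, so they converge.

(3) For large $j$ the cluster of $b_j$ lies in $B(b,2r)$. Passing to the limit in the integral over this ball, we find $t_0\in O_x\cap B(b,2r)$. For large $j$ the point $t_0$ belongs to $O_{x_j}$, and hence to the cluster of $b_j$, because $4r<R$. Now argue as in (2).
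\end{proof}

\begin{lemma}\label{pilot}
Let $X$ have the marker property and let $\Omega\ne\emptyset$ be open. There is $r>0$ such that for every $R\ge10r$ there is $p\in C_\Omega(X)$ for which $\max\{|p|-1/2,0\}$ is an $(r,R)$-marker.
\end{lemma}
\begin{proof}
Take $\hat\varphi\in C_c^\infty(\Omega)$ with $\varphi(0)=1$, and $r$ with $|\varphi(t)|<1/4$ for $|t|\ge r/2$. Using the sites of a $(1,R')$-marker, with $R'$ large, put
$$p(x)=\sum_b\min\{1,m_b/m_*\}\,\varphi(-b).$$
The tails of this series are uniformly small. If $x_j\to x$, then in any bounded region the sites of $x_j$ not supplied by Lemma \ref{sites}(2) have masses tending to zero, by Lemma \ref{sites}(3). So $p$ is continuous. Moreover
$$I_p(x)(t)=\sum_b\min\{1,m_b/m_*\}\,\varphi(t-b),$$
whence $p\in C_\Omega(X)$.

If $R'$ is large, all sites except one nearest to $t$ contribute less than $1/4$ in total. Thus $|I_p(x)(t)|>1/2$ holds at each site of mass at least $m_*$, and it can hold only at distance less than $r/2$ from a site. It remains to require $R'\ge R+r+2$.
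\end{proof}

Now we construct the towers. A tower leaves part of each orbit uncovered. The point of (1) below is that its cubes cover the whole orbit after each has been moved and enlarged by one unit. Weighted Voronoi cells have been used in this subject before \cite{GLT,GQT}. Here we contract each cell slightly towards its site, which separates the cells from one another.

\begin{proposition}\label{tower}
Let $X$ have the marker property, let $\Omega\ne\emptyset$ be open and let $l\ge1$ be an integer. There are $p\in C_\Omega(X)$, an $l$-base $\Sigma$ and a continuous map $\tau:\Sigma\to\R^k$ such that:
\begin{enumerate}
\item for every $x$, the cubes $q+\tau(T_qx)+Q_{l+1}$ with $T_qx\in\Sigma$ cover $\R^k$;
\item if $x\in\Sigma$ and $I_p(x)=I_p(y)$, then $y\in\Sigma$ and $\tau(y)=\tau(x)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $L=l+1$ and $\lambda=1-1/(2L)$, so that $\lambda L=l+1/2$. Apply Lemma \ref{pilot} with $R=10r+4L^2\sqrt k$. We use the sites of the marker $\max\{|p|-1/2,0\}$. These sites and their masses depend only on $I_p(x)$.

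For a site $b$ of $x$ let $W_b(x)$ be the set of $t$ such that
\begin{equation}\label{cell}
|t-b|^2+1/m_b\le|t-b'|^2+1/m_{b'}\quad\text{for all sites $b'$ of $x$}.
\end{equation}
These cells cover $\R^k$. Lemma \ref{sites}(1), applied to $T_tx$, gives
\begin{equation}\label{cellbound}
|t-b|^2+1/m_b\le M^2+1/m_*\qquad(t\in W_b(x)).
\end{equation}
For $n\in\Z^k$ call $(b,n)$ \textit{active} for $x$ if $b$ is a site and $W_b(x)$ meets $b+Ln+Q_L$. Attach to this pair the point $q=b+\lambda Ln$.

We claim that the points attached to distinct active pairs satisfy
\begin{equation}\label{apart}
\|q-q'\|_\infty>l.
\end{equation}
If $b=b'$, this follows from $\lambda L>l$. Otherwise choose $t=b+Ln+e\in W_b(x)$ and $t'=b'+Ln'+e'\in W_{b'}(x)$ with $e,e'\in Q_L$. Adding the inequalities \eqref{cell} for $t$ and $t'$ gives $(t-t')\cdot(b-b')\ge0$. Since
$$q-q'=(1-\lambda)(b-b')+\lambda(t-t')-\lambda(e-e'),$$
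we get $|q-q'|\ge(1-\lambda)|b-b'|-L\sqrt k\ge L\sqrt k$. This proves \eqref{apart}.

Let $\Sigma_n$ be the set of $x$ for which $(-\lambda Ln,n)$ is active. Then $T_qx\in\Sigma_n$ exactly when $q$ is attached to an active pair $(b,n)$ of $x$. Each $\Sigma_n$ is closed. Indeed, let $x_j\in\Sigma_n$ tend to $x$, put $b=-\lambda Ln$, and take $t_j\in W_b(x_j)\cap(b+Ln+Q_L)$. We may assume $t_j\to t$. By \eqref{cellbound} and Lemma \ref{sites}(3), $b$ is a site of $x$ and its masses converge. By Lemma \ref{sites}(2) the inequalities \eqref{cell} pass to the limit, so $t\in W_b(x)$.

By \eqref{cellbound} only finitely many $\Sigma_n$ are nonempty. By \eqref{apart} they are disjoint and their union $\Sigma$ is an $l$-base. Put $\tau=(1-\lambda)Ln$ on $\Sigma_n$. The cubes in (1) are then the cubes $b+Ln+Q_L$ of the active pairs, and these cover every cell. Assertion (2) holds because the construction uses only $I_p(x)$.
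\end{proof}

\section{Construction of an embedding mapping}

\subsection{Overview}
We divide the spectrum into one wide band and countably many narrow ones. Reserving a band for a tiling is an idea of \cite{GT2,GQT}, and the Baire category scheme follows \cite{L}. For each accuracy $\epsilon$ we perturb the signal in the wide band and use three narrow bands which have not been used before:
$$\begin{array}{rcl}
\text{first narrow band}&\longrightarrow&\text{a tower},\\
\text{wide band}&\longrightarrow&\text{the orbit inside this tower},\\
\text{second narrow band}&\longrightarrow&\text{a much larger tower},\\
\text{third narrow band}&\longrightarrow&\text{the orbit outside the first tower}.
\end{array}$$
The data in the last line are sparse, so a linear map compresses them into a narrow band. Proposition \ref{tower}(1) ensures that the second tower has a place for all of them.

\subsection{One scale}
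Let $X$ have the marker property and let $\kappa\in\{1,2\}$. Let $\Omega$ be a bounded open set with $\mdim X<\kappa|\Omega|$. Fix $\delta<|\Omega|$ with $\mdim X<\kappa\delta$, and take $K$, $C$, $\Psi$ from Lemma \ref{interpolation}.

\begin{proposition}\label{scale}
Let $f_0:X\to\CC$ be continuous, let $\epsilon,\gamma>0$, and let $\Omega'\ne\emptyset$ be open. There are $f_1\in C_K(X)$ with $\|f_1\|_\infty\le\gamma$ and $g\in C_{\Omega'}(X)$ such that $(I_{f_0+f_1},I_g)$ is $(\kappa,\epsilon)$-separating for $d$.
\end{proposition}
\begin{proof}
Choose disjoint open balls $\Omega_1,\Omega_2,\Omega_3\subset\Omega'$ and $0<\delta'<|\Omega_3|$. Choose an $\epsilon$-embedding $c:(X,d_1)\to\R^{m-1}$, for some $m$, and put $\eta=\delta'/(3m)$. Take $0<\epsilon'\le\epsilon$ such that $d(x,y)<\epsilon'$ implies
$$|\langle I_{f_0}(x)-I_{f_0}(y),\psi\rangle|<\gamma/(2C)\qquad(\psi\in\Psi).$$
Fix an integer $l\ge2$ so large that Lemma \ref{interpolation} applies and
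\begin{equation}\label{choice}
\Widim_{\epsilon'}(X,d_l)<\kappa\delta l^k,\qquad\Big(\frac{l-1}{l+1}\Big)^k>1-\eta.
\end{equation}

\textit{Step 1: inside the first tower.}
Take $p\in C_{\Omega_1}(X)$, $\Sigma$ and $\tau$ from Proposition \ref{tower} for this $l$. If $d_l(x,y)<\epsilon'$, then $\|A_{f_0}(x)-A_{f_0}(y)\|<\gamma/(2C)$. Lemma \ref{position} gives $u:X\to\CC^N$ which is $(\kappa,\epsilon')$-separating for $d_l$ and satisfies $\|u-A_{f_0}\|_\infty\le\gamma/C$. Lemma \ref{interpolation}, applied to $u-A_{f_0}$, gives $f_1\in C_K(X)$ with $\|f_1\|_\infty\le\gamma$ and
\begin{equation}\label{inside}
A_{f_0+f_1}=u\quad\text{on }\Sigma.
\end{equation}

\textit{Step 2: outside the first tower.}
Let $E=T_{Q_{l-1}}\Sigma$, a closed set. Put $\chi(x)=d(x,E)$ and $G=(\chi,\chi c):X\to\R^m$. For a large integer $l'$ put
$$\mathbf G(x)=\big(G(T_jx)\big)_{j\in\{0,\dots,l'\}^k}.$$
Since $\tau$ is bounded, Proposition \ref{tower}(1) shows that there are at least $(l'-O(1))^k/(l+1)^k$ points $q$ with $T_qx\in\Sigma$ and $q+Q_l\subset Q_{l'}$. The constant in $O(1)$ is independent of $x$ and $l'$. The corresponding cubes $q+Q_{l-1}$ are disjoint. Each contains at least $(l-1)^k$ integer points $j$, and $G(T_jx)=0$ at these points. By \eqref{choice}, for large $l'$ the number of nonzero entries of $\mathbf G(x)$ is at most
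$$m\eta(l'+1)^k\le\delta'(l')^k/2\qquad\text{for all }x.$$

Take $l'$ so large that Lemma \ref{interpolation} also applies to $\Omega_3,\delta',l'$. Denote its number and its maps by $N'\ge\delta'(l')^k$ and $A'_f$. Let $V$ be a Vandermonde matrix with distinct nodes, with $N'$ rows and one column for each entry of $\mathbf G$. Any $N'$ or fewer columns are independent, and $\mathbf G(x)-\mathbf G(y)$ has at most $N'$ nonzero entries. So $V\mathbf G(x)$ determines $\mathbf G(x)$.

Take $p'\in C_{\Omega_2}(X)$, $\Sigma'$ and $\tau'$ from Proposition \ref{tower} for $l'$. By Lemma \ref{interpolation} there is $f'\in C_{\Omega_3}(X)$ with
\begin{equation}\label{outside}
A'_{f'}(x)=V\mathbf G(T_{\tau'(x)}x)\qquad(x\in\Sigma').
\end{equation}
We set $g=p+p'+f'$.

\textit{Step 3: separation.}
Suppose that $I_{f_0+f_1}$ and $I_g$ are constant on $Z\in\mathcal C_\kappa$. By Lemma \ref{sum} so are $I_p$, $I_{p'}$ and $I_{f'}$. All these maps are then constant on every translate of $Z$. Fix $x\in Z$.

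Assume first that $T_{-t}x\in\Sigma$ for some $t\in Q_l$. By Proposition \ref{tower}(2), $T_{-t}Z\subset\Sigma$. By \eqref{inside}, $u$ is constant on $T_{-t}Z$. This set therefore has $d_l$-diameter less than $\epsilon'$, and $Z$ has $d$-diameter less than $\epsilon$.

Assume now that $x\notin T_{Q_l}\Sigma$. By Proposition \ref{tower}(1) we can write
$$0=q+\tau'(T_qx)+j+e,\qquad T_qx\in\Sigma',\quad j\in\{0,\dots,l'\}^k,\quad e\in Q_1.$$
Then $T_qZ\subset\Sigma'$ and $\tau'$ is constant on $T_qZ$. By \eqref{outside}, $\mathbf G$ is constant on $T_{-j-e}Z$, so $G$ is constant on $T_{-e}Z$. Our assumption gives $T_{-e}x\notin E$, so the constant value of $\chi$ there is positive. Hence $c$ is constant on $T_{-e}Z$. This set has $d_1$-diameter less than $\epsilon$, and again $Z$ has $d$-diameter less than $\epsilon$.
\end{proof}

\subsection{All scales}

\begin{theorem}\label{dense}
Let $X$ have the marker property and let $\Omega\subset\R^k$ be a bounded open set. If $\mdim X<|\Omega|$, then the functions $F$ with $I_F$ injective are dense in $C_\Omega(X)$. If $\mdim X<2|\Omega|$, then the functions $F$ with $I_F$ light are dense in $C_\Omega(X)$.
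\end{theorem}
\begin{proof}
Take $\kappa=1$ or $\kappa=2$, respectively, and let $f_0\in C_\Omega(X)$. Enlarge the compact set $K\subset\Omega$ so that $f_0\in C_K(X)$. The open set $\Omega\setminus K$ is nonempty. Choose a closed ball in it, and disjoint open balls $\Omega_1,\Omega_2,\dots$ inside that ball.

Let $\mathcal O_n$ be the set of $f\in C_K(X)$ such that $(I_f,I_g)$ is $(\kappa,1/n)$-separating for some $g\in C_{\Omega_n}(X)$. It is dense by Proposition \ref{scale}. It is also open. Indeed, fix $g$, and suppose that $f_j\to f$ and that $(I_{f_j},I_g)$ is constant on some $Z_j\in\mathcal C_\kappa$ of diameter at least $1/n$. A Hausdorff limit point of the $Z_j$ lies in $\mathcal C_\kappa$ and has diameter at least $1/n$, and $(I_f,I_g)$ is constant on it.

By Baire's theorem there is $f\in\bigcap_n\mathcal O_n$ as close to $f_0$ as we wish. Choose corresponding functions $g_n$. Multiplying them by positive constants, we can make $\sum\|g_n\|_\infty$ arbitrarily small. Then $F=f+\sum g_n$ lies in $C_\Omega(X)$. By Lemma \ref{sum}, $I_F$ is $(\kappa,1/n)$-separating for all $n$.
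\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(1)]
Apply Theorem \ref{dense} with $\Omega=S^\circ$ and normalize $F$. In the real case use $\Omega=S^\circ\cap\{\xi_1>0\}$, which has measure $|S^\circ|/2$. Since $\overline F\in C_{-\Omega}(X)$, Lemma \ref{sum} shows that $I_{F+\overline F}$ is injective.
\end{proof}

\subsection{Changing the spectrum}

\begin{proof}[Proof of Theorem \ref{change}]
Let $I_f:X\to\BC(S)$ be an embedding. Put $\Omega=S_1^\circ$ and choose $|S|<\delta_0<\delta<|\Omega|$. Apply Lemma \ref{interpolation} to $\Omega$ and $\delta$. Apply Lemma \ref{sampling} to $S$ and $\delta_0$, with $\epsilon=1/2$ and $L=l+1$. For large $l$ the map $\Gamma$ has at most $N$ components, and we regard it as a map to $\CC^N$. Take $p\in C_{\Omega\setminus K}(X)$, $\Sigma$ and $\tau$ from Proposition \ref{tower}. Choose $f'\in C_K(X)$ with
$$A_{f'}(x)=\Gamma I_f(T_{\tau(x)}x)\qquad(x\in\Sigma).$$

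Suppose $I_{f'+p}(x)=I_{f'+p}(y)$ and put $v=I_f(x)-I_f(y)$. If $T_qx\in\Sigma$, then by Lemma \ref{sum} and Proposition \ref{tower}(2) we have $\Gamma\sigma_{q+\tau(T_qx)}v=0$. Hence $|v|\le\frac12\|v\|_\infty$ on $q+\tau(T_qx)+Q_{l+1}$. These cubes cover $\R^k$, so $v=0$ and $x=y$. A multiple of $f'+p$ gives the required embedding.
\end{proof}

\section{Optimality of the constant}

\subsection{The example}
We use the block construction of \cite{LW} over a triod, as Lindenstrauss and Tsukamoto \cite{LT} did for cubical shifts. Let $Y\subset\CC$ be the union of the three segments from $0$ to the cube roots of unity. A \textbf{template} is a pattern of symbols from $Y\cup\{*\}$. A \textbf{filling} of it replaces every star by a point of $Y$.

We define odd integers $L_j$ and templates $w_j$ on $\Lambda_j=\Z^k\cap[-L_j/2,L_j/2]^k$, starting with $L_0=1$ and $w_0=*$. Given $w_j$, choose a finite set of $2\times\dots\times2$ arrays of fillings of $w_j$ which is $2^{-j}$-dense among all such arrays in the maximum distance. Let $L_{j+1}$ be a large odd multiple of $L_j$. Tile $\Lambda_{j+1}$ by copies of $w_j$, and overwrite disjoint groups of tiles by the chosen arrays. We leave the central tile untouched and overwrite a proportion at most $2^{-j-3}$ of the tiles. The result is $w_{j+1}$. The proportion $\nu_j$ of stars in $w_j$ decreases to a limit $\nu\ge3/4$.

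Let $Z\subset Y^{\Z^k}$ consist of the points which, for every $j$, are concatenations of fillings of $w_j$ along some translate of $L_j\Z^k$. This set is closed and shift invariant. Since $w_{j+1}$ extends $w_j$, the templates define a template $w_\infty$ on $\Z^k$. Let $\Theta$ be its set of stars. On each tile $\Lambda_j+L_jn$ the template $w_\infty$ is either a filling of $w_j$ or $w_j$ itself. In the second case we call the tile \textbf{unfilled}. At least $3/4$ of the tiles in $\Lambda_{j'}$ are unfilled, for every $j'\ge j$. Every filling of $w_\infty$ belongs to $Z$.

The system $Z$ is minimal. Indeed, a pattern of side $L_j$ occurring in $Z$ lies in a $2\times\dots\times2$ array of fillings of $w_j$, so it occurs up to an error $2^{-j}$ in every point of $Z$. It follows that all points have the same stabilizer. This stabilizer is trivial: as $\nu>1/2$, for each $n\ne0$ there are two stars differing by $n$, and they can be filled differently.

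Let $X$ be the suspension of $Z$. Its points are the classes $[x,s]$ of $(x,s)\in Z\times\R^k$ under $(x,s+n)\sim(\sigma_nx,s)$, and $T_t[x,s]=[x,s+t]$. It is a free minimal flow.

\begin{lemma}\label{example}
$\mdim X\le\nu$.
\end{lemma}
\begin{proof}
Let $\theta:\R^k\to[0,1]$ be continuous, equal to $1$ on $[-r,L+r]^k$ and to $0$ off $[-r-1,L+r+1]^k$. The formula $[x,s]\mapsto[(\theta(n-s)x_n)_n,s]$ defines a continuous map from $X$ to the suspension of $Y^{\Z^k}$. Given $\epsilon$, it is an $\epsilon$-embedding for $d_L$ if $r$ is large, independently of $L$.

Fix $j$. Restrict $s$ to a closed cube of side $1/2$, and fix the translate of $L_j\Z^k$ used by $x$. The image point is then determined by $s$ and by its coordinates at no more than $\nu_jL^k+O(L^{k-1})$ starred positions. Since $\dim Y=1$, the whole image is a finite union of compact sets of dimension at most $\nu_jL^k+O(L^{k-1})$. So $\mdim X\le\nu_j$ for every $j$.
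\end{proof}

\begin{proposition}\label{noembedding}
If $|S^\circ|<\nu$, then $X$ does not embed in $\BC(S)$.
\end{proposition}

For the next two subsections we suppose that $\Phi:X\to\BC(S)$ is an embedding and that $\eta=(\nu-|S^\circ|)/3$ is positive.

\subsection{The boundary of the spectrum}
Let $\square=[-1,1]^2$. There is a continuous map $y:\square\to Y$ with $y(z)\ne y(-z)$ for $z\ne0$. To get one, cut the plane into three equal sectors at the origin. Send a point of the $i$th sector to the $i$th leg of $Y$, at a height equal to half its distance from the boundary of the sector.

For $z\in\square^\Theta$ let $x(z)$ be the filling of $w_\infty$ by the symbols $y(z_i)$, and put
$$G(z)=\tfrac12\big(\Phi[x(z),0]-\Phi[x(-z),0]\big)\in\BC(S).$$
The map $G$ is continuous and odd. It has two further properties.
\begin{enumerate}
\item[(a)] There is a decreasing function $\omega:[0,\infty)\to[0,2]$ tending to $0$ such that $|G(z)(t)-G(z')(t)|\le\omega(r)$ whenever $z=z'$ on $\Theta\cap B(t,r)$.
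\item[(b)] There are $r_0,c_0>0$ such that $\int_{B(i,r_0)}|G(z)|^2\ge c_0$ whenever $z_i\in\partial\square$.
\end{enumerate}
Property (a) follows from equivariance and uniform continuity. For (b), let $c>0$ be the minimum of $|y(z)-y(-z)|$ on $\partial\square$. The pairs $(x,x')\in Z^2$ with $|x_0-x'_0|\ge c$ form a compact set. On it, the continuous functions $\int_{B(0,r)}|\Phi[x,0]-\Phi[x',0]|^2$ increase with $r$ and are eventually positive at each pair. So one of them has a positive minimum, and equivariance gives (b).

We need two estimates for truncations. If $\|v\|_\infty\le1$, $\varphi$ is a Schwartz function and $Q$ is a large cube, then Minkowski's inequality gives, for $a=1,2$,
$$\|1_Q(v*\varphi)-(1_Qv)*\varphi\|_a\le\int|Q\triangle(Q+s)|^{1/a}|\varphi(s)|\,ds=o(|Q|^{1/a}).$$
Fix a closed ball $B$ whose interior contains $S$. Uniformly in $v\in\BC(S)$ we obtain
\begin{align}
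|\widehat{1_Qv}(\xi)|&=o(|Q|)\qquad\text{for each fixed }\xi\notin S,\label{trunc1}\\
\int_{\R^k\setminus B}|\widehat{1_Qv}|^2&=o(|Q|).\label{trunc2}
\end{align}
For \eqref{trunc1} take $a=1$ and $\hat\varphi$ supported off $S$ with $\hat\varphi(\xi)=1$. For \eqref{trunc2} take $a=2$ and $\hat\varphi$ supported in $B$ and equal to $1$ near $S$.

The difficulty lies in the frequencies in $F=B\setminus S^\circ$, a set which contains $\partial S$. We use that every point of $F$ is a limit of points outside $S$. Let $L=L_j$. The functions $|\hat v|^2$, where $|v|\le1$ and $v$ is supported in a cube of side $L$, have a common Lipschitz constant. Cut $F$ into small pieces and move the mass of each to a nearby point outside $S$. This gives a finitely supported measure $\mu$ on $\R^k\setminus S$, depending on $j$ and of total mass $|F|$, such that all these $v$ satisfy
\begin{equation}\label{quadrature}
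\int_F|\hat v|^2\le\int|\hat v|^2\,d\mu+1.
\end{equation}

Regard $H=L^2(\mu)$ as a real Euclidean space with inner product $(a,b)=\operatorname{Re}\int a\overline b\,d\mu$. Let $\gamma$ be a standard Gaussian vector in $H$. The \textbf{Gaussian width} of a bounded set $E\subset H$ is $w(E)=\mathbb E\sup_{a\in E}(a,\gamma)$.

Let $Q$ range over the cubes $[-L/2,L/2]^k+Ln$, $n\in\Z^k$, which correspond to the tiles of level $j$. Identify $\square^{\Theta\cap Q}$ with the set of $z\in\square^\Theta$ vanishing off $Q$, and put
$$E_Q=\big\{\widehat{1_QG(z)}:z\in\square^{\Theta\cap Q}\big\}\subset H.$$
This compact set contains $0$, so $w(E_Q)\ge0$.

\begin{lemma}\label{width}
For each $j$ one can choose an unfilled cube $Q$ so that $w(E_Q)=o(L^k)$ as $j\to\infty$.
\end{lemma}
\begin{proof}
Put $g(t)=\int\gamma(\xi)e^{2\pi\sqrt{-1}t\cdot\xi}\,d\mu(\xi)$. Then $(\hat v,\gamma)=\operatorname{Re}\int v\overline g$ for $v\in L^1$, and $\mathbb E|g(t)|^2=2|F|$ for every $t$.

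Let $j'>j$ and $\mathbf Q=[-L_{j'}/2,L_{j'}/2]^k$. Fix a value of $\gamma$. In every $Q\subset\mathbf Q$ choose $z^Q\in\square^{\Theta\cap Q}$ maximizing $\operatorname{Re}\int_QG(z^Q)\overline g$, and put $z=\sum_Qz^Q$. Comparing $G(z^Q)$ with $G(z)$ on $Q$ by (a), we get
$$\sum_{Q\subset\mathbf Q}\sup_{a\in E_Q}(a,\gamma)\le\sup_{v\in\BC(S)}\Big|\int_{\mathbf Q}v\overline g\Big|+\sum_{Q\subset\mathbf Q}\int_Q\omega(\dist(t,\partial Q))|g(t)|\,dt.$$
The measure $\mu$ has finite support outside $S$. So by \eqref{trunc1} the expectation of the first term on the right is $o(|\mathbf Q|)$ as $j'\to\infty$ with $j$ fixed. For large $j'$ the average of $w(E_Q)$ over $Q\subset\mathbf Q$ is therefore at most
$$1+\sqrt{2|F|}\int_{Q_L}\omega(\dist(t,\partial Q_L))\,dt.$$
This quantity is $o(L^k)$. At least half of the cubes are unfilled, so one of them has width at most twice the average.
\end{proof}

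\subsection{An antipodal argument}
We use the $M^*$ bound of Milman and of Pajor and Tomczak-Jaegermann in the following form \cite[Theorem 9.4.2]{Ve}. There is an absolute constant $C_1$ such that, for every bounded set $E\ni0$ in a Euclidean space $H$ and every integer $m\ge1$, some linear map $\Gamma:H\to\R^m$ satisfies
$$\|a\|\le C_1w(E)/\sqrt m\qquad(a\in E\cap\ker\Gamma).$$

\begin{proof}[Proof of Proposition \ref{noembedding}]
Let $j$ be large and take $Q$ from Lemma \ref{width}. Then $\square^{\Theta\cap Q}=[-1,1]^{2n}$ with $n\ge\nu L^k$. Choose $\Gamma$ for the set $E_Q$, with $\lceil\eta L^k\rceil$ rows. We impose two conditions on $v=1_QG(z)$. The first is $\Gamma\hat v=0$. The second is that $v$ be orthogonal to the eigenvectors of $1_QP_{S^\circ}1_Q$ with eigenvalue at least $1/2$. By Lemma \ref{landau}, these conditions say that a continuous odd map $[-1,1]^{2n}\to\R^m$ vanishes at $z$, where
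$$m\le(2|S^\circ|+2\eta)L^k\le2n-4\eta L^k.$$

The $m$-skeleton of $[-1,1]^{2n}$ is $(m-1)$-connected. Extending over one hemisphere at a time, we obtain a continuous odd map from the $m$-sphere into it. By the Borsuk--Ulam theorem our conditions have a solution $z$ in this skeleton. At least $4\eta L^k$ real coordinates of $z$ equal $\pm1$, so $z_i\in\partial\square$ for at least $2\eta L^k$ indices $i$. For large $j$ at least $\eta L^k$ of these satisfy $B(i,r_0)\subset Q$. By (b),
\begin{equation}\label{energy}
\|v\|_2^2\ge c_0\eta(2r_0+1)^{-k}L^k.
\end{equation}

On the other hand, the orthogonality condition gives $\int_{S^\circ}|\hat v|^2\le\frac12\|v\|_2^2$. By \eqref{quadrature}, the choice of $\Gamma$ and Lemma \ref{width},
$$\int_F|\hat v|^2\le\frac{C_1^2w(E_Q)^2}{\eta L^k}+1=o(L^k).$$
Together with \eqref{trunc2} and Plancherel's theorem, this gives $\|v\|_2^2=o(L^k)$, contradicting \eqref{energy}.
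\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(2)]
Proposition \ref{noembedding} and Theorem \ref{main1}(1) imply $\mdim X\ge\nu$. So $\mdim X=\nu$ by Lemma \ref{example}. A linear time change gives the required flow $X_\alpha$ for every $\alpha>0$.

Suppose that $X_\alpha$ embeds in $\BR(S)$, where $S=-S$. For $\epsilon>0$ take $\hat\varphi\in C_c^\infty(\{\xi_1>-\epsilon\})$ equal to $1$ near $S\cap\{\xi_1\ge0\}$. A real function has symmetric spectrum, so $v\mapsto v*\varphi/\|\varphi\|_1$ embeds $\BR(S)$ in $\BC(S\cap\{\xi_1\ge-\epsilon\})$. Hence $|S^\circ\cap\{\xi_1>-\epsilon\}|\ge\alpha$. Letting $\epsilon\to0$ gives $|S^\circ|/2\ge\alpha$.
\end{proof}

\section{Universality of $\mathcal M_\alpha$}

Our construction is an equivariant form of Pasynkov's partial products \cite{P}. Its input is the light map of Theorem \ref{dense}. For $\Z$-actions, finite-to-one maps under the analogous dimension condition are due to Levin \cite{Le} and to Gutman and Wang \cite{GW}.

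Let $\Pi:X\to X'$ be a light map of compact metric spaces and let $\epsilon>0$. Each fiber is covered by finitely many disjoint open sets of diameter less than $\epsilon$, and $\Pi$ is closed. Therefore:
\begin{itemize}\item[$(*)$]
every point of $X'$ has an open neighborhood whose preimage is a finite disjoint union of open sets of diameter less than $\epsilon$.
\end{itemize}

\begin{lemma}\label{light}
If $\Pi:X\to X'$ is a light equivariant map of flows, then $\mdim X\le\mdim X'$.
\end{lemma}
\begin{proof}
Apply $(*)$ with the metric $d_1$ on $X$. Let $\delta$ be a Lebesgue number of the resulting cover of $(X',d')$, and let $L$ be an integer. If $U\subset X'$ is open and has $d'_L$-diameter less than $\delta$, then $\Pi^{-1}(T_nU)$ splits as in $(*)$ for every $n\in\{0,\dots,L-1\}^k$. Pulling these splittings back and intersecting them, we split $\Pi^{-1}(U)$ into disjoint open sets of $d_L$-diameter less than $\epsilon$. Doing this for all members of a cover does not raise its multiplicity. So $\Widim_\epsilon(X,d_L)\le\Widim_\delta(X',d'_L)$.
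\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For each $j$ the functions $t\mapsto\chi_j(\sigma_tv)$ have a common modulus of continuity. If $g_j$ has opposite signs at two points, then it vanishes on the segment between them. So twice that modulus works for every possible $g_j$. By the Arzel\`a--Ascoli theorem $\mathcal M_\alpha$ is compact, and it is a flow.

On a fiber of the projection $\mathcal M_\alpha\to\BC(S)$, each coordinate $g_j(t)$ takes at most two values. So the projection is light. Lemma \ref{light} and \eqref{upper} give $\mdim\mathcal M_\alpha\le2|S|=\alpha$.

Let $X$ have the marker property and $\mdim X<\alpha$. By Theorem \ref{dense} there is a light equivariant map $\Pi:X\to\BC(S)$. The sets $V_j=\{\chi_j>0\}$ form a base of $\BC(S)$. If $x\ne x'$ and $\Pi(x)=\Pi(x')$, then by $(*)$ there are $V_j\ni\Pi(x)$ and a continuous $\lambda:\Pi^{-1}(V_j)\to\{\pm1\}$ with $\lambda(x)\ne\lambda(x')$. The same $\lambda$ separates all nearby pairs. By the Lindel\"of property, countably many such functions separate all these pairs. Each $V_j$ is repeated infinitely often, so we may assign them distinct indices and call them $\lambda_j$. For unused indices put $\lambda_j=1$.

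The function $f_j=\lambda_j\cdot(\chi_j\circ\Pi)$, extended by zero, is continuous on $X$. The map
$$x\mapsto\big(\Pi(x),I_{f_1}(x),I_{f_2}(x),\dots\big)$$
embeds $X$ in $\mathcal M_\alpha$. In particular $\mathcal M_\alpha$ contains the flows $X_{\alpha'}$ of Section 5 for all $\alpha'<\alpha$. Hence $\mdim\mathcal M_\alpha=\alpha$.
\end{proof}

\section{Further remarks}

\begin{remark}\label{free}
The marker property cannot be replaced by freeness in Theorem \ref{main1}(1). Dranishnikov and Levin \cite{DL} constructed a free isometric $\Z$-action which embeds in no shift $([0,1]^N)^\Z$. Its suspension is a free equicontinuous real flow, so it has mean dimension zero. It embeds in no $\BC(S)$, since sampling on $N^{-1}\Z$ for large $N$ would then embed their action in a cubical shift.
\end{remark}

\begin{remark}
Embeddings are generic. Under the first hypothesis of Theorem \ref{dense}, the functions $F$ with $I_F$ injective form a dense $G_\delta$ subset of the uniform closure of $C_\Omega(X)$, because being an $\epsilon$-embedding is an open condition. By Bernstein's inequality, a small multiple of such an $F$ embeds $X$ in the one-Lipschitz members of $\BC(\overline\Omega)$, the kind of space used in \cite{JQT}.
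\end{remark}

\begin{remark}
Theorem \ref{dense}, Lemma \ref{light} and \eqref{upper} characterize mean dimension by bandwidth. For a flow $X$ with the marker property, $\mdim X$ is the infimum of $2|S|$ over the compact sets $S$ for which there is a light equivariant map $X\to\BC(S)$.
\end{remark}

\begin{remark}
Two cases are not decided here. Theorem \ref{main1} determines the optimal constant, but says nothing when $\mdim X=|S^\circ|$. For an individual flow, Theorem \ref{change} leaves open the range $|S^\circ|\le\beta(X)\le|S|$, which is a single value when $|\partial S|=0$.
\end{remark}

\section*{Appendix}

We complete the proof of Proposition \ref{mdim} by showing that $\mdim\BC(S)\ge2|S|$. For intervals this is proved in \cite{JQT}, and the real version for boxes is stated in \cite{GQT}. When $S$ has empty interior there are no nonzero Schwartz functions with spectrum in $S$, so we replace interpolation by a volume estimate. After scaling, assume that $S\subset(-1/2,1/2)^k$ and $|S|>0$.

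An $L^2$ function with spectrum in $S$ satisfies $\|v\|_2^2=\sum_{\Z^k}|v(i)|^2$ and $v=\sum_{\Z^k}v(i)\varphi(\cdot-i)$, where $\hat\varphi\in C_c^\infty((-1/2,1/2)^k)$ equals $1$ near $S$. Call the real and imaginary parts of the $v(i)$ the \textit{coordinates} of $v$. There is a constant $c>0$ such that $cv\in\BC(S)$ whenever all coordinates lie in $[-1,1]$. Let $\Pi v\in\R^N$, $N=2L^k$, be the vector of coordinates over $\{0,\dots,L-1\}^k$. The operators $P_S1_QP_S$ and $1_QP_S1_Q$ have the same nonzero eigenvalues. So Lemma \ref{landau} gives a space $E$ of such functions, of real dimension $n=(2|S|+o(1))L^k$, on which $\|v\|_2^2\le2|\Pi v|^2$.

Let $P\subset E$ be the convex set of functions with all coordinates in $[-1,1]$. Vaaler's theorem \cite{Va} states that every $n$-dimensional central section of a cube $[-1,1]^M$ has volume at least $2^n$. Restriction to finitely many coordinates, including those of $\Pi$, is injective and one-Lipschitz on $E$. Hence $P$ is a decreasing intersection of bounded sets of volume at least $2^n$, and $\operatorname{vol}P\ge2^n$.

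Fix an integer $q\ge1$ and consider the map $v\mapsto\lfloor q\Pi v\rfloor$ from $P$ to $\{-q,\dots,q\}^N$. Its fibers have diameter at most $\sqrt{2N}/q$. So their volume is at most $(4\pi eN/n)^{n/2}q^{-n}\le C^Nq^{-n}$, with $C$ absolute. Its image therefore contains a set $A$ of at least $q^n(2C)^{-N}$ vectors which are congruent to each other modulo $2$.

We now use a counting argument from \cite{MV}. Say that $A$ \textit{shatters} a pair $(J,s)$, with $J\subset\{1,\dots,N\}$ and $s\in\{-q,\dots,q\}^J$, if for every $e\in\{\pm1\}^J$ some $a\in A$ satisfies $e_i(a_i-s_i)\ge1$ for all $i\in J$. We claim that $A$ shatters at least $\#A$ pairs. A singleton shatters the empty pair. Otherwise choose a coordinate $i$ and an integer $s_i$, of parity opposite to that of the $a_i$, which cut $A$ into nonempty parts $A_+$ and $A_-$. A pair shattered by either part is shattered by $A$. A pair shattered by both does not involve $i$, and adjoining $(i,s_i)$ to it gives a pair shattered by $A$ but by neither part. The claim follows by induction. Thus a shattered pair with $m=\#J$ maximal satisfies
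$$q^n(2C)^{-N}\le2^N(2q+1)^m.$$

For each $e\in\{\pm1\}^J$ choose $v_e\in P$ over a corresponding point of $A$. Extend $e\mapsto cv_e$ to a map $[-1,1]^J\to\BC(S)$ which is affine in each variable. The $i$th coordinate of the image is at least $c(s_i+1)/q$ on the face $e_i=1$ and at most $cs_i/q$ on the opposite face. So the images of opposite faces are at $D_L$-distance at least $c/q$. By Lebesgue's covering theorem \cite{HW}, an open cover of $[-1,1]^m$ in which no member meets two opposite faces has multiplicity at least $m+1$. Therefore $\Widim_{c/q}(\BC(S),D_L)\ge m$. Letting $L\to\infty$ we get
$$\mdim\BC(S)\ge\frac{2|S|\log q-2\log(4C)}{\log(2q+1)},$$
and the right side tends to $2|S|$ as $q\to\infty$. \qed

\end{document}
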